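# Microscopic derivation of Eilenberger theory, the Meissner effect, and the upper critical field at all temperatures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in the weak coupling limit the BCS free energy converges to Eilenberger's quasiclassical free energy. This holds for every value of $T/T_c$, including zero, and for magnetic fields of the order of the upper critical field. The field may be prescribed or generated self-consistently. We deduce the Meissner effect for minimizers of the BCS functional. We also prove that the normal state loses linear stability on the Helfand–Werthamer curve throughout $0<T<T_c$, and that an arc of this curve is the phase boundary of the nonlinear theory.

## 1. Introduction and results

### 1.1 Previous results

Helfand and Werthamer [HW] predicted a universal curve $B_{c2}(T)$, $0<T<T_c$, for the upper critical field of a clean, weakly coupled superconductor. The nonlinear theory used by physicists in this temperature range is the quasiclassical theory of Eilenberger [E] and Larkin–Ovchinnikov [LO].

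The rigorous derivations of magnetic properties concern the endpoint $T\to T_c$.

- Frank, Hainzl, Seiringer and Solovej derived Ginzburg–Landau theory and the shift of $T_c$ in external fields of zero flux [FHSS1, FHSS2].
- Frank, Hainzl and Langmann obtained the slope of $B_{c2}$ at $T_c$ in the linearized theory [FHL].
- Deuchert, Hainzl and Maier derived Ginzburg–Landau theory and this slope from the nonlinear functional, for general external fields [DHM1, DHM2]. In [DHM1] they single out self-consistent fields as an important problem.
- Frank, Hainzl and Ou Yang recently treated critical points without fields [FHO].

Away from $T_c$ there are results on the translation-invariant model [HHSS, FHNS], qualitative existence and stability results [CS], and upper bounds on critical temperatures [R]. A Meissner effect was proved for a strong-coupling lattice model in [BP]. To my knowledge, Eilenberger theory and the Helfand–Werthamer curve have not been derived rigorously from the BCS functional, nor has any effective theory with a self-generated field.

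### 1.2 The BCS functional

The dispersion relation is $(p^2-1)/2$ and the interaction is $-2\lambda V$. Here $V\ge0$ is bounded, radial and compactly supported in $\mathbb R^3$. With the spherical Bessel functions $j_l$, put
$$w_l=\int V(r)j_l(|r|)^2dr,\qquad \varphi_*(r)=w_0^{-1}V^{1/2}(r)j_0(|r|).$$
We assume s-wave pairing: $w_0>w_l$ for all $l\ge1$. Since $\sum(2l+1)j_l^2=1$, this holds for instance for every $V\neq0$ supported in the unit ball.

Let $\chi_T(E)=\tanh(E/2T)/E$ and $\mathsf B_T=V^{1/2}\chi_T((-\nabla^2-1)/2)V^{1/2}$. The zero-field critical temperature is given by $\lambda\|\mathsf B_{T_c}\|=1$ [HHSS]. Our small parameter is
$$h=T_c(\lambda),$$
which tends to zero with $\lambda$. We measure lengths in units of the coherence length $1/h$ and energies in units of $T_c$. Thus
$$t=T/T_c,\qquad p_A=-i\nabla+A,\qquad \mathfrak h_A=(h^2p_A^2-1)/(2h),$$
and the physical field is $h^2\operatorname{curl}A$.

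We use the periodic setting of [DHM1]. Fix $b\ge0$ and a lattice $\Lambda=\Lambda_\perp\times L\mathbb Z$ with cell $Q$, such that $b$ times the cell area of $\Lambda_\perp$ lies in $2\pi\mathbb Z$. We write
$$A=A_b+a,\qquad A_b(x)=\tfrac b2\,e_3\wedge x,\qquad a\in\mathcal A,$$
where $\mathcal A$ is the space of periodic, divergence-free $H^1$ fields of mean zero. Let $\operatorname{tr}$ be the trace per unit volume, and set $\tau=\pi h^2\operatorname{tr}$ and $\|X\|_\tau^2=\tau X^*X$.

A *state* is an operator
$$0\le\Gamma=\begin{pmatrix}\gamma&\alpha\\ \bar\alpha&1-\bar\gamma\end{pmatrix}\le1$$
on $L^2(\mathbb R^3;\mathbb C^2)$ with $\operatorname{tr}(1+p_{A_b}^2)\gamma<\infty$. It must commute with $\mathsf T_\ell\oplus\bar{\mathsf T}_\ell$ for $\ell\in\Lambda$, where $\mathsf T_\ell f(x)=e^{iA_b(\ell)\cdot x}f(x+\ell)$.

Put $f_t(E)=-t\ln(1+e^{-E/t})$ and $f_0(E)=\min(E,0)$. The BCS free energy, relative to the free Fermi gas and multiplied by $4\pi^2h^2$, is
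$$\mathcal F_{h,t}(\Gamma,a)=4\pi\big[\tau\,\mathfrak h_A\gamma+t\,\tau\,\Gamma\ln\Gamma-\tau f_t(\mathfrak h_0)\big]-\mathcal I(\alpha)+\mathcal M(a),$$
$$\mathcal I(\alpha)=\frac{4\pi^2h\lambda}{|Q|}\int_Q\int_{\mathbb R^3}V\Big(\frac{x-y}h\Big)|\alpha(x,y)|^2dy\,dx,\qquad \mathcal M(a)=\frac{\kappa^2}{|Q|}\int_Q|\operatorname{curl}a-B_{\rm ex}|^2 .$$
Here $B_{\rm ex}$ is a periodic applied field in $L^2_{\rm loc}$. The constant $\kappa>0$ is proportional to the ratio of the London penetration depth to the coherence length. It is kept fixed as $h\to0$.

### 1.3 The Eilenberger functional

Let $\mathcal H$ consist of the $\psi\in L^2_{\rm loc}(\mathbb R^3)$ with $\psi(x+\ell)=e^{-2iA_b(\ell)\cdot x}\psi(x)$ for $\ell\in\Lambda$. Let $\mathbb E$ be the average over $x\in Q$ and directions $v\in S^2$. Norms $\|\cdot\|_p$, $\|\cdot\|=\|\cdot\|_2$ and inner products of functions of $(x,v)$ refer to $\mathbb E$.

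Put $D=\nabla+2iA$. For $\psi\in\mathcal H$ and $\omega>0$, let $u=u_\omega(x,v)$ be the unique solution with $|u|\le1$ of
$$v\cdot Du=\psi-2\omega u-\bar\psi u^2 \tag{1}$$
(see Lemma 5). This is the Riccati form [S] of Eilenberger's equation. Define
$$\Phi_\omega=\operatorname{Re}\langle\psi,u_\omega\rangle,\qquad e_\omega(\psi,a)=\|\psi\|^2/\omega-2\Phi_\omega\ge0,$$
$$\mathcal E^0_t(\psi,a)=\|\psi\|^2\ln t+2\pi t\sum_\omega e_\omega(\psi,a),\qquad \mathcal E_t=\mathcal E_t^0+\mathcal M .$$
Sums over $\omega$ always run over $\omega=(2n+1)\pi t$, $n\ge0$. The functional $\mathcal E_t$ does not depend on $V$.

### 1.4 Results

**Theorem 1 (Eilenberger theory).** *Let $t>0$ and $h\to0$.*

*(a) If $\mathcal F_{h,t}(\Gamma_h,a_h)\le C$, there is $(\psi,a)\in\mathcal H\times\mathcal A$ such that, along a subsequence, $a_h\rightharpoonup a$ in $H^1$,*
$$-2\lambda h^2V^{1/2}(r)\,\alpha_h(x,x+hr)\to\psi(x)\varphi_*(r)\quad\text{in }L^2(Q\times\mathbb R^3),$$
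*and $\liminf\mathcal F_{h,t}(\Gamma_h,a_h)\ge\mathcal E_t(\psi,a)$.*

*(b) (External field.) For smooth $a\in\mathcal A$, $\ \inf_\Gamma\mathcal F_{h,t}(\Gamma,a)\to\min_\psi\mathcal E_t(\psi,a)$.*

*(c) (Self-generated field.) $\inf_{\Gamma,a}\mathcal F_{h,t}\to\min_{\psi,a}\mathcal E_t$. If $(\Gamma_h,a_h)$ minimizes $\mathcal F_{h,t}$ up to $o(1)$, then the limit in (a) minimizes $\mathcal E_t$, and $a_h\to a$ strongly in $H^1$.*

*(d) The infima in (b) and (c) converge uniformly on bounded subsets of $t\ge0$, the limit at $t=0$ being defined by continuity.*

**Corollary 2 (Meissner effect).** *Let $b=0$ and let $B_{\rm ex}$ be divergence-free with mean zero. For each $\kappa$, let $(\Gamma_h,a_h)$ minimize $\mathcal F_{h,t}$ up to $o(1)$. If $t\ge1$, then $\operatorname{curl}a_h\to B_{\rm ex}$ in $L^2$. If $0<t<1$, then*
$$\lim_{\kappa\to0}\ \limsup_{h\to0}\|\operatorname{curl}a_h\|=0 .$$

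So the applied field penetrates fully above $T_c$. Below $T_c$ it is expelled when the penetration depth is small.

The Helfand–Werthamer curve $b_{c2}(t)$, $0<t<1$, is defined by
$$\ln t+J\big(b_{c2}(t)/t^2\big)=0,\qquad J(y)=\int_0^\infty\frac{2\pi\,ds}{\sinh 2\pi s}\int_0^1\big(1-e^{-ys^2(1-z^2)/2}\big)dz .$$
The function $J$ increases strictly from $0$ to $\infty$.

Let $\Xi_t(E,E')=(\tanh\frac E{2t}+\tanh\frac{E'}{2t})/(E+E')$ and $V_h=V((x-y)/h)$. On $L^2_{\rm symm}(\mathbb R^3\times\mathbb R^3)$, with no periodicity, define
$$\mathcal L=h^{-1}V_h^{1/2}\,\Xi_t(\mathfrak h_{A_b,x},\mathfrak h_{A_b,y})\,V_h^{1/2}.$$
Then $1-\lambda\mathcal L$ is the stability operator of [FHL] in our units.

**Theorem 3 (The Helfand–Werthamer curve).** *Locally uniformly in $t,b>0$,*
$$\lim_{h\to0}\lambda^{-1}\inf\operatorname{spec}(1-\lambda\mathcal L)=\pi^{-2}w_0\big(\ln t+J(b/t^2)\big).$$
*Hence for every $0<t<1$ and small $h$, the normal state is linearly unstable if $b<b_{c2}(t)$ and linearly stable if $b>b_{c2}(t)$.*

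One has $J(y)\sim7\zeta(3)y/(24\pi^2)$ as $y\to0$, and $J(y)=\frac12\ln(2e^{\gamma_E-2}y/\pi^2)+o(1)$ as $y\to\infty$, where $\gamma_E$ is Euler's constant. This gives the universal ratio of [HW],
$$b_{c2}(0+)/|b_{c2}'(1)|=7\zeta(3)e^{2-\gamma_E}/48=0.727\ldots$$

**Theorem 4 (Nonlinear phase boundary).** *Take $a=0$, $B_{\rm ex}=0$ and $\Lambda=b^{-1/2}\Lambda_1$, where $\Lambda_1$ is a lattice as above for $b=1$. Let $0<t<1$. Let $\Gamma_n$ be the normal state, given by $\gamma=f_t'(\mathfrak h_{A_b})$ and $\alpha=0$.*

*(a) If $0<b<b_{c2}(t)$, then $\Gamma_n$ does not minimize $\mathcal F_{h,t}(\cdot,0)$ for small $h$.*

*(b) If $b>b_{c2}(t)$ and $\mathcal E_t(\psi,0)>0$ for all $\psi\ne0$, then $\Gamma_n$ is the unique minimizer for small $h$.*

*(c) There is $t_*<1$, depending only on $\Lambda_1$, such that the positivity condition in (b) holds for all $t_*<t<1$ and $b>b_{c2}(t)$.*

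**Scope.** These are weak coupling results, whereas the Ginzburg–Landau results above hold at fixed coupling. The cell $Q$ is arbitrary but fixed as $h\to0$. For $t\le t_*$ I do not exclude a first-order transition above $b_{c2}$; Theorem 4(b) reduces this to a question about the $h$-independent functional $\mathcal E_t$. Such transitions do occur in spin-imbalanced BCS models [LR].

### 1.5 Method and standard tools

The order parameter is not small here, so one cannot expand in it. Instead we write the free energy as a one-body quadratic form plus a sum of *nonnegative* terms, one for each frequency $\omega$. Each term is at least a quarter of its own quadratic approximation (Lemma 8), which gives compactness. Its limit then follows from strong resolvent convergence to Andreev operators. The use of Andreev determinants is familiar in physics [KKSL].

We use the Gibbs variational principle, the fact that pinching increases entropy, and the following three inequalities. They hold for the trace per unit volume by Bloch–Floquet decomposition.

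**(K)** With $\gamma_0=f_t'(\mathfrak h)$ and $0\le\gamma\le1$ (cf. [FHSS1, Lemma 1]),
$$\operatorname{tr}\big[\mathfrak h\gamma+t\gamma\ln\gamma+t(1-\gamma)\ln(1-\gamma)-f_t(\mathfrak h)\big]\ge\operatorname{tr}(\gamma-\gamma_0)\chi_t(\mathfrak h)^{-1}(\gamma-\gamma_0).$$

**(LT)** For periodic $U\ge0$, $\ \operatorname{tr}(p_A^2-U)_-\le C\,\mathbb EU^{5/2}$, uniformly in $A$. The Birman–Schwinger proof of [LT] applies, by the diamagnetic inequality.

**(Lip)** For Lipschitz $f$, $\ \|f(|X|)-f(|Y|)\|_\tau\le\sqrt2\operatorname{Lip}(f)\|X-Y\|_\tau$. This is the usual Hilbert–Schmidt Lipschitz bound for self-adjoint operators, applied to $\left(\begin{smallmatrix}0&X^*\\X&0\end{smallmatrix}\right)$.

Throughout, $\Theta(y,x)=-\int_{[x,y]}A\cdot dl$, integrated along the segment from $x$ to $y$.

## 2. Properties of the Eilenberger functional

The Andreev operator on $L^2(\mathbb R^3;\mathbb C^2)$ is
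$$H_v=\begin{pmatrix}v\cdot p_A&\psi\\ \bar\psi&-v\cdot p_{-A}\end{pmatrix}.$$
Fix a real $\eta\in C_c^\infty(\mathbb R^3)$ with $\sum_{\ell\in\Lambda}\eta(x+\ell)^2=1/|Q|$. Put $\eta_{\xi,j}=e^{i\xi v\cdot x}\eta\,\mathbf e_j$, where $\mathbf e_1,\mathbf e_2$ is the standard basis of $\mathbb C^2$.

**Lemma 5.** *Let $\psi\in\mathcal H$ and $a\in\mathcal A$.*

*(a) On almost every line, (1) has a unique solution with $|u|\le1$, and*
$$\Phi_\omega=\mathbb E\frac{2\omega|u|^2}{1-|u|^2}=2\omega\|u\|^2+\mathbb E|u|^2\operatorname{Re}\bar\psi u=\mathbb E\frac{2\operatorname{Re}\bar\psi u-2\omega|u|^2}{1+|u|^2}. \tag{2}$$
*Hence $2\omega\|u\|\le\|\psi\|$ and $0\le\Phi_\omega\le\|\psi\|^2/2\omega$. Moreover $\Phi_\omega$ is continuous in $(\psi,a)\in L^2\times L^2$.*

*(b) $H_v$ is essentially self-adjoint on $C_c^\infty$, $\Phi_\omega$ is locally Lipschitz and differentiable in $\omega$, and*
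$$\omega\,\mathbb E\sum_j\int_{\mathbb R}\frac{d\xi}{2\pi}\,\|(H_v-i\omega)^{-1}\eta_{\xi,j}\|_{L^2(\mathbb R^3)}^2=1+\partial_\omega\Phi_\omega. \tag{3}$$

These identities are versions of those of Kotani [K] and Johnson–Moser [JM].

*Proof.* (a) On almost every line $x+sv$, the functions $\psi$ and $A$ are in $L^2_{\rm loc}$, and we can gauge $A$ away. Equation (1) gives
$$\partial_s|u|^2=2(1-|u|^2)\operatorname{Re}\bar\psi u-4\omega|u|^2, \tag{4}$$
so the unit disc is forward invariant. The solutions with $u(-n)=0$ are locally equicontinuous, and a subsequence converges to a global solution.

Every global solution with $|u|\le1$ has the form $u=if_1/f_2$ with $H_vf=i\omega f$. For such $f$,
$$\partial_s(|f_2|^2-|f_1|^2)=2\omega|f|^2. \tag{5}$$
As $|f_2|\ge|f_1|$, it follows that $f$ is square integrable at $-\infty$ and $|f_2|^2-|f_1|^2=2\omega\int_{-\infty}^s|f|^2>0$. Two such $f$ have a constant, integrable Wronskian, so they are proportional. This proves uniqueness and $|u|<1$. By uniqueness, $u(\cdot,v)\in\mathcal H$.

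The derivative of a periodic function has mean zero. Multiply (4) by $(1+\epsilon-|u|^2)^{-1}$, by $1$, and by $(1+|u|^2)^{-1}$, then average and let $\epsilon\downarrow0$. This gives (2).

If $(\psi_n,a_n,\omega_n)$ converges, then a subsequence converges in $L^2_{\rm loc}$ on almost every line. Equicontinuity and uniqueness give $u_n\to u$ almost everywhere, which proves continuity.

(b) An $L^2$ distributional solution of $H_vf=\pm if$ solves the ordinary differential equation on almost every line, and vanishes by (5). So $H_v$ is essentially self-adjoint, and it is the direct integral of the operators on the lines.

Put $\tilde u(x,v)=\overline{u(x,-v)}$. The solutions that are square integrable at $-\infty$ and $+\infty$ are pointwise proportional to $(-iu,1)$ and $(1,-i\tilde u)$ respectively. The Green's matrix $G(s,y)$ of a line jumps by $\operatorname{diag}(i,-i)$ at $s=y$. Its first column therefore has the one-sided limits $c_+(1,-i\tilde u)$ and $c_-(-iu,1)$, with $c_+=i/(1+u\tilde u)$ and $c_-=-i\tilde uc_+$. By (5),
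$$2\omega\int|G(s,y)\mathbf e_1|^2ds=|c_+|^2(1-|\tilde u|^2)+|c_-|^2(1-|u|^2)=\operatorname{Re}\frac{1-u\tilde u}{1+u\tilde u}(y)=:\nu(y).$$
The second column gives the same value. By Plancherel's theorem on each line, the left side of (3) equals $\mathbb E\nu$.

Now take $u=u_{\omega'}$ and $\tilde u=\tilde u_\omega$. By (1),
$$\partial_s\ln(1+u\tilde u)=\psi\tilde u-\bar\psi u+2(\omega-\omega')\frac{u\tilde u}{1+u\tilde u}.$$
The fraction is dominated by $(1-|\tilde u_\omega|)^{-1}$, whose mean is at most $2+\Phi_\omega/\omega$ by (2). Averaging the real part shows that $\Phi_\omega$ is locally Lipschitz. Letting $\omega'\to\omega$ gives $\partial_\omega\Phi_\omega=\mathbb E\nu-1$. ∎

Next we introduce the linearized objects. Let $T_y\psi(x)=e^{2i\Theta(x,x-y)}\psi(x-y)$, so that $T_{sv}=e^{-sv\cdot D}$ is isometric in every $L^p$. Put
$$R_v=(2\omega+v\cdot D)^{-1}=\int_0^\infty e^{-2\omega s}T_{sv}\,ds,\qquad S=1-2\omega R_v,$$
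$$q_\omega(\psi,a)=\frac{\|\psi\|^2}\omega-2\operatorname{Re}\langle\psi,R_v\psi\rangle=\frac{\|S\psi\|^2}\omega=\int_0^\infty e^{-2\omega s}\|\psi-T_{sv}\psi\|^2ds. \tag{6}$$
Note that $\|S\psi\|\le\|\psi\|$ and $\|S\psi\|_p\le\|D\psi\|_p/2\omega$. Equation (1) says that
$$\psi-2\omega u=S\psi+N,\qquad N=2\omega R_v(\bar\psi u^2),\qquad\|N\|\le\|\psi u\|. \tag{7}$$

Let $y=2\omega\|u\|_4^2$. We have $\omega e_\omega=\|\psi-2\omega u\|^2+2\omega(\Phi_\omega-2\omega\|u\|^2)$, so (2) gives
$$y^2\le\omega e_\omega-\|\psi-2\omega u\|^2\le y\|\psi u\|. \tag{8}$$
Also $\big|\|\psi u\|-y\big|\le\|\psi-2\omega u\|$. Together with (7) and (8), this yields, with universal constants,
$$c\,q_\omega\le e_\omega\le C\big(q_\omega+\omega^{-1}\|\psi u\|^2\big). \tag{9}$$

To compare two potentials $a,a'$, use $|e^{2i\theta}-e^{2i\theta'}|^2\le4|\theta-\theta'|$. The $v$-average of $\int_0^s|a-a'|(x+rv)\,dr$ equals $\int_{|z|<s}|a-a'|(x+z)(4\pi|z|^2)^{-1}dz$. Hölder's inequality then gives
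$$\|(T^a_{sv}-T^{a'}_{sv})\psi\|^2\le C(s^{1/4}+s)\|a-a'\|_4\|\psi\|^2. \tag{10}$$

**Lemma 6.** *Let $\psi_n\rightharpoonup\psi$ in $\mathcal H$ and $a_n\rightharpoonup a$ in $H^1$. If $\limsup_n\sum_{\omega\le\Omega}q_\omega(\psi_n,a_n)\le C$ for every $\Omega$, then $\psi_n\to\psi$ in norm.*

*Proof.* The $v$-average of $R_v$ has a kernel of modulus $e^{-2\omega|x-y|}/(4\pi|x-y|^2)$, so it is compact on $\mathcal H$. By (10) and Rellich's theorem it converges in norm along $a_n$. If $\|\psi_n\|^2\to\|\psi\|^2+d$ along a subsequence, then $q_\omega(\psi_n,a_n)\to q_\omega(\psi,a)+d/\omega$. Since $\sum1/\omega=\infty$, we get $d=0$. ∎

**Lemma 7.** *If $\mathcal E_t(\psi,a)<\infty$ and $a_n\to a$ in $H^1$, there are smooth $\psi_n\in\mathcal H$ with $\mathcal E_t(\psi_n,a_n)\to\mathcal E_t(\psi,a)$.*

*Proof.* Let $T^0_y$ and $D_0$ refer to $a=0$. Let $I_\epsilon=\int\varrho_\epsilon(y)T^0_y\,dy$, where $\varrho_\epsilon$ is a standard mollifier supported in $|y|\le\epsilon\le1$. Then $I_\epsilon$ is a contraction on every $L^p$. Moreover $\|I_\epsilon\psi\|_\infty\le C\epsilon^{-3/2}\|\psi\|$, $\|D_0I_\epsilon\|\le C/\epsilon$ and $\|[D_0,I_\epsilon]\|\le C$.

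Take $\psi_n=I_{1/n}\psi$. Each $e_\omega(\psi_n,a_n)$ converges by Lemma 5, so we only need a summable majorant.

Put $\epsilon_\omega=\min(1,\omega^{-1/3})$ and $\psi'=I_{1/n}I_{\epsilon_\omega}\psi$. For the pair $(\psi_n,a_n)$,
$$\|S\psi_n\|+\|\psi_nu\|\le2\|\psi_n-\psi'\|+\frac{\|D\psi'\|+\|\psi'\|_\infty\|\psi\|}{2\omega}\le2\|\psi-I_{\epsilon_\omega}\psi\|+C\omega^{-1/2}.$$
By (9), $e_\omega(\psi_n,a_n)\le C\omega^{-1}\|\psi-I_{\epsilon_\omega}\psi\|^2+C\omega^{-2}$.

Since $\sum_\omega\omega^{-1}\varrho_{\epsilon_\omega}(y)\le C|y|^{-3}$, the first terms sum to at most $C\int_0^1\|\psi-T^0_{sv}\psi\|^2ds/s$. This is finite by (6), (9) and (10). ∎

## 3. Duality and a determinant inequality

Let $a$ be smooth, $t>0$ and $\mathfrak h=\mathfrak h_A$, so that $\bar{\mathfrak h}=\mathfrak h_{-A}$. A *profile* is a function $\varphi\in\mathcal H\otimes L^2(\{V>0\})$ for which the kernel
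$$\Delta(x,y)=h^{-3}V^{1/2}(r)\,\varphi(x,r)\,e^{i\Theta(y,x)},\qquad y=x+hr,$$
is symmetric. The operator $\Delta$ is locally Hilbert–Schmidt and of finite range, hence bounded. Put
$$\delta=\begin{pmatrix}0&\Delta\\ \bar\Delta&0\end{pmatrix},\qquad H_\Delta=\begin{pmatrix}\mathfrak h&0\\0&-\bar{\mathfrak h}\end{pmatrix}+\delta,\qquad G_\Delta(\omega)=(H_\Delta-i\omega)^{-1},\qquad M=\delta G_0(\omega).$$
Then $1+M$ has the bounded inverse $1-\delta G_\Delta$. With $F(s)=s^2-1-2\ln s\ge(s-1)^2$, define
$$e_{h,\omega}=\tau F(|1+M|),\qquad q_{h,\omega}=2\|\operatorname{Re}M\|_\tau^2,\qquad L_{h,\omega}=\|M\|_\tau^2-e_{h,\omega}.$$
Finally let
$$\mathcal S(\Gamma)=4\pi\big[\tau\,\mathfrak h\gamma+t\,\tau\,\Gamma\ln\Gamma-\tau f_t(\mathfrak h)\big].$$
This is nonnegative and vanishes only at the normal state.

**Lemma 8.** *For every profile,*
$$\inf_\Gamma\{\mathcal S(\Gamma)+4\pi\operatorname{Re}\tau\Delta^*\alpha\}=-2\pi t\sum_\omega L_{h,\omega}, \tag{11}$$
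$$L_{h,\omega}-L_{h,\Omega}=\int_\omega^\Omega2s\big(\|G_0(s)\|_\tau^2-\|G_\Delta(s)\|_\tau^2\big)ds, \tag{12}$$
$$e_{h,\omega}\ge\tfrac14q_{h,\omega}. \tag{13}$$

*Proof.* First replace $\Delta$ by $\Delta_n=1(\mathfrak h\le n)\Delta1(\bar{\mathfrak h}\le n)$. By pinching, the problem is then finite-dimensional in each Bloch fibre. By the Gibbs principle, the infimum in (11) equals
$$-2\pi t\,\tau\big[\ln\cosh(H_{\Delta_n}/2t)-\ln\cosh(H_0/2t)\big].$$
Since $M$ is off-diagonal, $\tau(|1+M|^2-1)=\|M\|_\tau^2$. Multiplicativity of determinants therefore gives
$$L_{h,\omega}=\tau\ln|1+M|^2=\tau\big[\ln(H_{\Delta_n}^2+\omega^2)-\ln(H_0^2+\omega^2)\big].$$
Now (11) follows from $\cosh(E/2t)=\prod_\omega(1+E^2/\omega^2)$, and (12) by differentiation.

Let $n\to\infty$ at fixed $h$. Then $\|\Delta_n-\Delta\|_\tau\to0$, and $|1+M|$ has spectrum in a fixed compact subset of $(0,\infty)$. By (Lip) applied to $\sqrt F$, each $L_{h,\omega}$ converges, and $|L_{h,\omega}|\le C\|M\|_\tau^2\le C\omega^{-2}$. The left side of (11) converges because $\tau\alpha\alpha^*\le\tau\gamma\le C(1+\mathcal S)$. The right side of (12) converges by the resolvent identity.

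For (13) we use an idea of Fan and Hoffman [FH]. Write $1+M=U|1+M|$ with $U$ unitary, and put $Z=1+M-U$. Then $\|Z\|_\tau^2\le e_{h,\omega}$, and
$$\operatorname{Re}M=\operatorname{Re}Z+\operatorname{Re}U-1\le\operatorname{Re}Z .$$
Testing this against the positive part $(\operatorname{Re}M)_+$ gives $\|(\operatorname{Re}M)_+\|_\tau\le\|Z\|_\tau$. Conjugation by $\operatorname{diag}(1,-1)$ changes the sign of $M$. Hence $\|(\operatorname{Re}M)_+\|_\tau^2=\frac12\|\operatorname{Re}M\|_\tau^2=\frac14q_{h,\omega}$. ∎

Since $\chi_t(E)=4t\sum_\omega(E^2+\omega^2)^{-1}$, the *dual functional* can be written as
$$E_{h,t}(\varphi):=\frac{\pi^2}\lambda\|\varphi\|^2-2\pi t\sum_\omega L_{h,\omega}=\mathcal Q(\varphi)+2\pi t\sum_\omega e_{h,\omega},$$
where $\mathcal Q(\varphi)=\pi^2\lambda^{-1}\|\varphi\|^2-\pi\,\tau\Delta^*\chi_t(\mathfrak h)\Delta$.

Completing the square gives $-\mathcal I(\alpha)=\min_\varphi\{4\pi\operatorname{Re}\tau\Delta^*\alpha+\pi^2\lambda^{-1}\|\varphi\|^2\}$. The minimum is attained at
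$$\varphi_\alpha(x,r)=-2\lambda h^2V^{1/2}(r)e^{-i\Theta(x+hr,x)}\alpha(x,x+hr).$$
By (11), for all states $\Gamma$ and all profiles $\varphi$,
$$\mathcal S(\Gamma)-\mathcal I(\alpha)\ge E_{h,t}(\varphi_\alpha),\qquad\inf_\Gamma(\mathcal S-\mathcal I)\le E_{h,t}(\varphi). \tag{14}$$

## 4. Resolvent estimates

Fix $t_0>0$. Call $(a,t)$ *tame* if $a\in\mathcal A$ is smooth and
$$t_0\le t\le h^{-4/5},\qquad\|\operatorname{curl}A\|_{C^1}\le K:=th^{-1/3}.$$
Constants and $o(1)$ terms in this section are uniform over tame pairs. We use the phase approximation as in [FHL]. We estimate its error in $L^2$, because the $L^1$ error bounds of [FHL] are not small in our regime.

Let $|z|\ge t$ and $d:=\operatorname{dist}(z,[-1/2h,\infty))\ge|z|/6$. The free resolvent kernel is
$$g_z(y)=\frac{e^{ik|y|}}{2\pi h|y|},\qquad k^2=h^{-2}(1+2hz),\qquad m:=\operatorname{Im}k>0 .$$
From $2d/h=\operatorname{dist}(k^2,[0,\infty))\le2|k|m$ we get $m\ge c|z|(1+h|z|)^{-1/2}\ge c't$. Also $h\|g_z\|_{L^2}=(2\pi m)^{-1/2}$. Define $n_z$ by
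$$(\mathfrak h_A-z)^{-1}(y,x)=e^{i\Theta(y,x)}g_z(y-x)+n_z(y,x),$$
and note that $n_z(y,x)=\overline{n_{\bar z}(x,y)}$.

**Lemma 9.** *For all $x,y$,*
$$h\|n_z(\cdot,x)\|_{L^2}\le Ch^{1/3}m^{-1/2},\qquad h^2|n_z(y,x)|\le Ch^{1/3}t^2m^{-2},$$
$$h^3|p_An_z(\cdot,x)|(x)\le C(1+h|z|)h^{1/3}t^2m^{-2}+Ch^3K^2 .$$

*Proof.* The potential in the radial gauge centred at $x$ is
$$A_x(y)=A(y)+\nabla_y\Theta(y,x)=\int_0^1s\operatorname{curl}A(x+s(y-x))\wedge(y-x)\,ds .$$
It is orthogonal to $y-x$, and $|A_x|+|\operatorname{div}A_x|\le CK|y-x|$. Since $g_z$ is radial, applying $\mathfrak h_A-z$ to $e^{i\Theta}g_z$ gives the Dirac mass at $x$ plus
$$\rho_x=\tfrac h2e^{i\Theta}(|A_x|^2-i\operatorname{div}A_x)g_z,\qquad|\rho_x(y)|\le CK^2(1+|y-x|)e^{-m|y-x|}.$$
Thus $n_z(\cdot,x)=-(\mathfrak h_A-z)^{-1}\rho_x$, with $\|\rho_x\|_{L^2}\le CK^2m^{-3/2}$.

The first bound follows from $\|(\mathfrak h_A-z)^{-1}\|\le6/t$. It shows that the rows of the resolvent kernel have $L^2$ norm at most $Ch^{-1}m^{-1/2}$. The second bound then follows by Cauchy–Schwarz.

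For the third, put $y=x+hr$. The function $\tilde n=e^{-i\Theta}n_z$ satisfies
$$\big[(-i\nabla_r+hA_x)^2-1-2hz\big]\tilde n=-2he^{-i\Theta}\rho_x,$$
and $hA_x$ is bounded in $C^1(|r|\le1)$. The interior $W^{2,4}$ estimate gives $|\nabla_r\tilde n(0)|\le C(1+h|z|)\sup|n_z|+ChK^2$. ∎

**Lemma 10.** *For every periodic vector field $a''$, and for $t\le\omega\le1/h$,*
$$\tau f_t(\mathfrak h_A)=\tau f_t(\mathfrak h_0)+o(1)t^2,\qquad|\tau\,(h\,a''\cdot p_A)f_t'(\mathfrak h_A)|\le Ct\|a''\|, \tag{15}$$
$$\pi h^2(\mathfrak h_A^2+\omega^2)^{-1}(x,x)=\frac{\operatorname{Re}\sqrt{1+2ih\omega}+o(1)}{2\omega}. \tag{16}$$

*Proof.* Use Cauchy's formula on the boundary of $\{\operatorname{Re}z>-1/h,\ |\operatorname{Im}z|<t+|\operatorname{Re}z|\}$, where Lemma 9 applies. On its left half, $|f_t|\le C|z|$, $|f_t'|\le C$ and $m\ge c|z|$. On its right half, $|f_t|/t+|f_t'|\le Ce^{-\operatorname{Re}z/t}$.

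The terms $e^{i\Theta}g_z$ produce the free kernels times $e^{i\Theta}$. For $f_t$ this gives $\tau f_t(\mathfrak h_0)$. For the second quantity in (15) it gives zero, because the free kernel is even and $A_x(x)=0$.

By Lemma 9, the terms $n_z$ contribute at most $Ch^{1/3}t^2\ln(1/h)$ and $C(h^{1/3}t+h^2K^2)\|a''\|$ respectively. This proves (15).

Formula (16) follows from Lemma 9 and $2i\omega(E^2+\omega^2)^{-1}=(E-i\omega)^{-1}-(E+i\omega)^{-1}$. ∎

For a profile $\varphi$ put $\varphi_v(x)=\int V^{1/2}(r)e^{iv\cdot r}\varphi(x,r)\,dr$. This bounded map sends $\psi\varphi_*$ to $\psi$.

**Lemma 11.** *For all profiles and all $\omega\ge t$,*
$$\mathcal Q(\varphi)=\pi^2\langle\varphi,(\lambda^{-1}-\mathsf B_{th})\varphi\rangle+o(1)\|\varphi\|^2,\qquad\|M\|_\tau^2\le C\|\varphi\|^2/\omega, \tag{17}$$
*where $\mathsf B_{th}$ acts in $r$. For bounded $t$ and $\omega$,*
$$\|M\|_\tau^2=\|\varphi_v\|^2/\omega+o(1)\|\varphi\|^2,\qquad\tau M^2=-2\langle\varphi_v,R_v\varphi_v\rangle+o(1)\|\varphi\|^2. \tag{18}$$

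*Proof.* We have $\frac12\|M\|_\tau^2=\tau\Delta^*(\mathfrak h^2+\omega^2)^{-1}\Delta$. By Lemma 9 with $z=\pm i\omega$, this is the $x$-average of a quadratic form in $V^{1/2}\varphi(x,\cdot)$ with kernel
$$e^{i\vartheta}\,\frac{e^{-hm|r-s|}\sin(h|r-s|\operatorname{Re}k)}{2\omega|r-s|}+O\Big(\frac{h^{1/3}t^2}{\omega m^2}\Big).$$
Here $k$ refers to $z=i\omega$, and $\vartheta$ is the flux through the triangle $x,\,x+hr,\,x+hs$. So $|\vartheta|\le CKh^2|r-s|$.

The kernel is bounded by $C/(\omega|r-s|)$, which gives the bound on $\|M\|_\tau$. For bounded $\omega$ it converges to $j_0(|r-s|)/2\omega$, which gives the first formula in (18).

Now multiply by $4\pi t$ and sum over $\omega$. Without the phase and the error term we obtain exactly $\pi^2\mathsf B_{th}$. The error terms sum to $O(h^{1/3})$. Using $e^{-x}\le x^{-1/2}$ and $m\ge c\,\omega^{1/2}$, removing the phase changes the summed kernel by at most $CKh^{3/2}|r-s|^{-1/2}$. Since $Kh^{3/2}\to0$, this proves (17).

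Finally,
$$\tau M^2=-\frac{2\pi h^2}{|Q|}\int_Qdx\iiint\overline{\Delta(x,y)}\,(\mathfrak h-i\omega)^{-1}(x,x')\,(\mathfrak h+i\omega)^{-1}(y,y')\,\Delta(x',y')\,dy\,dx'dy'.$$
Write $y=x+hr$, $y'=x'+hs$ and $Y=x-x'$. For fixed $r,s$ we estimate the kernel in $(x,x')$ by the Schur test.

By Cauchy–Schwarz and the $L^2$ bound in Lemma 9, the terms containing $n_{\pm i\omega}$ are $o(1)$. The four phases add up to $2\Theta(x,x')$, plus a flux of size $O(Kh(|Y|+h))$, and $Kh\to0$. Since $k=h^{-1}+i\omega+O(h)$,
$$2\pi h^2g_{i\omega}(Y)\,\overline{g_{i\omega}(Y+h(r-s))}\to\frac{e^{-2\omega|Y|}}{2\pi|Y|^2}\,e^{-i(r-s)\cdot Y/|Y|}$$
in $L^1(dY)$, uniformly for bounded $r,s$. Writing $Y$ in polar coordinates gives the second formula in (18). ∎

## 5. The quasiclassical limit

Let $W$ be the operator with kernel $V^{1/2}(r)j_0(|r-s|)V^{1/2}(s)$. Its nonzero eigenvalues are the $w_l$, and $\varphi_*$ spans its top eigenspace. Also $\|\varphi_*\|^2=1/w_0$ and $\langle\varphi_*,W\varphi_*\rangle=1$.

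As in [FHNS], there is a bounded operator $W'$ with
$$\pi^2\mathsf B_T=W\ln(1/T)+W'+o(1)\quad\text{in norm, as }T\to0 .$$
Indeed, the spectral density of $(-\nabla^2-1)/2$, multiplied on both sides by $V^{1/2}$, is Lipschitz near $E=0$ and equals $W/2\pi^2$ at $E=0$. Away from $E=0$, $\chi_T$ converges uniformly.

Hence $\lambda^{-1}=O(\ln(1/h))$, and the top eigenprojection $P_h$ of $\mathsf B_h$ converges in norm to the projection onto $\varphi_*$. For fixed $t$,
$$\pi^2(\lambda^{-1}-\mathsf B_{th})=\pi^2(\lambda^{-1}-\mathsf B_h)+W\ln t+o(1),\qquad\lambda^{-1}-\mathsf B_h\ge c\ln(1/h)(1-P_h). \tag{19}$$

In this section $t>0$ is fixed.

**Proposition 12.** *Let $(a_h,t)$ be tame and $a_h\rightharpoonup a$ in $H^1$. Let $\varphi_h$ be profiles with $\|\varphi_h\|\le C$ and $\mathcal Q(\varphi_h)+\frac{\pi t}2\sum_\omega q_{h,\omega}\le C$. Then, along a subsequence, $\varphi_h\to\psi\varphi_*$ in norm for some $\psi\in\mathcal H$, and*
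$$\liminf\mathcal Q(\varphi_h)\ge\|\psi\|^2\ln t,\qquad\liminf E_{h,t}(\varphi_h)\ge\mathcal E_t^0(\psi,a).$$

By (13), the last hypothesis holds whenever $E_{h,t}(\varphi_h)\le C$.

*Proof. Compactness.* By (17) and (19), $\varphi_h=\psi_h\varphi_*+o(1)$ with $\psi_h$ bounded in $\mathcal H$. Since $q_{h,\omega}=\|M\|_\tau^2+\operatorname{Re}\tau M^2$, formulas (17)–(19) give
$$\mathcal Q(\varphi_h)\ge\|\psi_h\|^2\ln t-o(1),\qquad q_{h,\omega}=q_\omega(\psi_h,a_h)+o(1). \tag{20}$$
By Lemma 6, a subsequence of $\psi_h$ converges in norm to some $\psi$.

*Resolvent convergence.* For a periodic operator $X$ put $X^v=e^{-iv\cdot x/h}Xe^{iv\cdot x/h}$. The quantity $\operatorname{tr}X^*X$ is the squared Hilbert–Schmidt norm of $X\eta$. Computing it with plane waves of momentum $(h^{-1}+\xi)v$ gives
$$\|X\|_\tau^2=\mathbb E\sum_j\int_{-1/h}^\infty\frac{d\xi}{2\pi}(1+h\xi)^2\|X^v\eta_{\xi,j}\|_{L^2(\mathbb R^3)}^2. \tag{21}$$

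Let $f\in C_c^\infty$. The potentials $A_h=A_b+a_h$ are divergence-free and converge in $L^4_{\rm loc}$. Therefore
$$\mathfrak h_{\pm A_h}^vf=v\cdot p_{\pm A_h}f+\tfrac h2p_{\pm A_h}^2f\to v\cdot p_{\pm A}f\quad\text{in }L^2 .$$
Since $h\|a_h\|_\infty\le ChK\to0$, we also have
$$\Delta^vf(x)=\int V^{1/2}(r)\varphi_h(x,r)e^{i\Theta(x+hr,x)}e^{iv\cdot r}f(x+hr)\,dr\to\psi(x)f(x)\quad\text{in }L^2,$$
and likewise $(\bar\Delta)^vf\to\bar\psi f$.

So $H_\Delta^v\to H_v$ on a core of $H_v$, and hence in the strong resolvent sense. By (21), Fatou's lemma and (3), and by (16), for $s\ge t$,
$$\liminf s\|G_\Delta(s)\|_\tau^2\ge1+\partial_s\Phi_s,\qquad s\|G_0(s)\|_\tau^2\to1. \tag{22}$$

*Conclusion.* Insert (22) in (12), apply Fatou's lemma again, and use $L_{h,\Omega}\le C/\Omega$ from (17). This gives
$$\limsup L_{h,\omega}\le2\Phi_\omega-2\Phi_\Omega+C/\Omega .$$
Let $\Omega\to\infty$. Since $\|M\|_\tau^2\to\|\psi\|^2/\omega$, we obtain $\liminf e_{h,\omega}\ge e_\omega(\psi,a)$. All these terms are nonnegative, so we may sum over $\omega$. ∎

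**Proposition 13.** *Let $\psi$ and $a$ be smooth. There are profiles $\varphi_h\to\psi\varphi_*$ with*
$$\|\Delta\|\le C,\qquad q_{h,\omega}\le C\omega^{-2},\qquad\mathcal Q(\varphi_h)\to\|\psi\|^2\ln t,\qquad E_{h,t}(\varphi_h)\to\mathcal E_t^0(\psi,a).$$

*Proof.* The function $P_h\varphi_*$ is radial. Define
$$\Delta(x,y)=h^{-3}(V^{1/2}P_h\varphi_*)\Big(\frac{y-x}h\Big)\Psi(x,y),\qquad\Psi=\tfrac12\big(\psi(x)e^{i\Theta(y,x)}+\psi(y)e^{i\Theta(x,y)}\big).$$
This kernel is symmetric, and its profile is $\psi P_h\varphi_*+O(h)$. The limit of $\mathcal Q$ follows from (17) and (19). The Schur test gives $\|\Delta\|\le C$.

Next, $M+M^*=G_0^*(H_0\delta+\delta H_0)G_0$. The nonzero blocks of $H_0\delta+\delta H_0$ are $\mathfrak h\Delta-\Delta\bar{\mathfrak h}$ and its adjoint. This operator has kernel
$$\tfrac h2(p_{A,x}-p_{A,y})\cdot(p_{A,x}+p_{A,y})\Delta(x,y).$$
The operator $p_{A,x}+p_{A,y}$ commutes with functions of $x-y$. So the three components $\Delta_j$ of $(p_{A,x}+p_{A,y})\Delta$ have profiles of bounded norm, and
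$$\mathfrak h\Delta-\Delta\bar{\mathfrak h}=\tfrac h2\sum_j(p_{A,j}\Delta_j-\Delta_j\bar p_{A,j}).$$
Now $\|hp_A(\mathfrak h\pm i\omega)^{-1}\|^2\le\omega^{-2}+h\omega^{-1}\le C/\omega$. Together with (17) for $\Delta_j$, this gives $q_{h,\omega}\le C\omega^{-2}$.

The spectrum of $|1+M|$ stays in a compact subset of $(0,\infty)$, on which $F(s)\le C(s^2-1)^2$. Hence
$$e_{h,\omega}\le C\|M+M^*+M^*M\|_\tau^2\le C\omega^{-2}. \tag{23}$$

Since $G_\Delta=(1-G_\Delta\delta)G_0$, the integrand in (21) for $G_\Delta$ is bounded by a constant times that for $G_0$. The latter converges pointwise, and its integral converges to the integral of its limit, by (16) and by (3) with $\psi=0$. By generalized dominated convergence, $s\|G_\Delta(s)\|^2_\tau\to1+\partial_s\Phi_s$.

By (17) and (23), $|L_{h,\Omega}|\le C/\Omega$. So (12) gives $L_{h,\omega}\to2\Phi_\omega$, that is, $e_{h,\omega}\to e_\omega$. The bound (23) allows us to sum over $\omega$. ∎

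## 6. Self-generated fields

A field of finite energy need not be tame, so we smooth it, as is customary for self-generated fields [EFS]. We pay for the rough part with a small fraction of $\mathcal S$.

Put $\ell=h^{1/50}$ and $\theta=h^{1/1000}$. For $a\in\mathcal A$ let $\beta=\|\operatorname{curl}a\|$. Split $a=a'+a''$, where $a'$ contains the Fourier modes of frequency at most $1/\ell$. The Bernstein and Sobolev inequalities give
$$\|\operatorname{curl}a'\|_{C^1}\le Ch^{-1/20}\beta,\qquad\|a''\|\le\ell\beta,\qquad\|a''\|_5^5\le C\ell^{1/2}\beta^5. \tag{24}$$

**Lemma 14.** *Suppose that $\beta\le C/h$ and that $(a',t)$ is tame. Form $E_{h,t}$ and $\varphi=\varphi_\alpha/(1-\theta)$ with the potential $A'=A_b+a'$. Then for every state*
$$\mathcal F_{h,t}(\Gamma,a)\ge\mathcal M(a)+(1-\theta)E_{h,t}(\varphi)-o(1)\big(t^2+\beta^2+\|\varphi\|^2\big). \tag{25}$$

*Proof.* Let $p$, $\mathfrak h$ and $\mathcal S$ refer to $A'$. Then $\mathfrak h_A\ge\mathfrak h+Y$, where $Y=h\,a''\cdot p=h\,p\cdot a''$. We claim that
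$$\theta\mathcal S+4\pi\,\tau Y\gamma\ge-o(1)(t^2+\beta^2). \tag{26}$$
Given (26), formula (15) yields $\mathcal F_{h,t}\ge\mathcal M+(1-\theta)\mathcal S-\mathcal I-o(1)(t^2+\beta^2)$. We then apply (14) with coupling $\lambda/(1-\theta)$. This changes the dual functional by $\pi^2\theta\lambda^{-1}\|\varphi\|^2=o(1)\|\varphi\|^2$, and (25) follows.

To prove (26), let $P=1(\mathfrak h\le1/h)$ and $\gamma_0=f_t'(\mathfrak h)$. By (16) and the series for $\chi_t$,
$$P(x,x)\le Ch^{-3},\qquad(P\chi_t(\mathfrak h))(x,x)\le Ch^{-2}\ln(1/h). \tag{27}$$
Since $ht\le h^{1/5}$, (16) also gives $\operatorname{tr}P^\perp e^{-\mathfrak h/2t}=O(h^\infty)$.

Pinch $\Gamma$ to its diagonal blocks. Then (K), and the Gibbs principle for $\mathfrak hP+\frac12\mathfrak hP^\perp$, give the two bounds
$$\mathcal S\ge4\pi\|\chi_t(\mathfrak h)^{-1/2}(\gamma-\gamma_0)\|_\tau^2,\qquad\mathcal S\ge2\pi\,\tau\,\mathfrak hP^\perp\gamma-O(h^\infty). \tag{28}$$

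*Low energies.* By (15), $|\tau PYP\gamma_0|\le Ct\ell\beta$; the contribution of $P^\perp\gamma_0$ is $O(h^\infty)\|a''\|$. Since $\|hpP\|\le\sqrt3$, (27) gives
$$\|PYP\chi_t(\mathfrak h)^{1/2}\|_\tau^2\le C\ell^2\beta^2\ln(1/h).$$
By Cauchy–Schwarz and the first bound in (28),
$$\tfrac\theta2\mathcal S+4\pi\,\tau PYP\gamma\ge-Ct\ell\beta-C\theta^{-1}\ell^2\beta^2\ln(1/h).$$

*High energies.* We have $Y-PYP=\operatorname{Re}[P^\perp Y(1+P)]$, and $hp^2\le3\mathfrak h$ on the range of $P^\perp$. By Cauchy–Schwarz,
$$\tfrac\theta4\mathfrak hP^\perp+Y-PYP\ge\tfrac{\theta h}{24}P^\perp\big(p^2-C\theta^{-2}|a''|^2\big)P^\perp-Ch\theta^{-1}P|a''|^2P .$$
Take the trace against $\gamma$, and use (LT), (24), (27) and the second bound in (28). This gives
$$\tfrac\theta2\mathcal S+4\pi\,\tau(Y-PYP)\gamma\ge-C\theta^{-4}\ell^{1/2}h^3\beta^5-C\theta^{-1}\ell^2\beta^2-O(h^\infty).$$
Since $h\beta\le C$ and $\theta^{-4}\ell^{1/2}\to0$, adding the two estimates proves (26). ∎

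### Proof of Theorem 1

**(a)** *A crude bound.* We have $\alpha\alpha^*\le\gamma$, and the entropy term only decreases if we replace $t$ by $1/h$. By the Gibbs principle and the diamagnetic inequality,
$$\mathcal F_{h,t}-\mathcal M\ge4\pi\,\tau f_{1/h}(\mathfrak h_A-C/h)\ge-Ch\operatorname{tr}e^{-h^2p_A^2/2}\ge-Ch^{-2}.$$
Hence $\beta=\|\operatorname{curl}a_h\|\le C/h$.

*A uniform bound.* Raise the temperature to $t'=\max(2,t,h^{1/4}\beta)$. By (24), $(a_h',t')$ is tame for small $h$. The free gas satisfies $|\partial_s\tau f_s(\mathfrak h_0)|\le Cs$ for $s\le1/h$, so $\mathcal F_{h,t}\ge\mathcal F_{h,t'}-Ct'^2$.

Since $\mathsf B_{t'h}\le\mathsf B_{2h}$, (17) and (19) give $E_{h,t'}(\varphi)\ge\mathcal Q(\varphi)\ge c\|\varphi\|^2$. Let $\varphi_h$ be the profile of Lemma 14; it does not depend on the temperature. Applying (25) at $t'$, we obtain
$$\mathcal M(a_h)+c\|\varphi_h\|^2\le C+o(1)\beta^2 .$$
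As $\mathcal M(a_h)\ge\kappa^2\beta^2/2-C$, both $\beta$ and $\|\varphi_h\|$ are bounded.

*The limit.* Now $(a_h',t)$ is tame, and (25) at temperature $t$ gives $E_{h,t}(\varphi_h)\le C$. Along a subsequence, $a_h$ and $a_h'$ converge weakly in $H^1$ to the same $a$. Part (a) follows from (25), Proposition 12 and the weak lower semicontinuity of $\mathcal M$. The phase in $\varphi_\alpha$ can be dropped, because it tends to one uniformly on $Q\times\operatorname{supp}V$.

**(b), (c)** For smooth $(\psi,a)$, formulas (14), (15) and Proposition 13 give
$$\limsup_{h\to0}\ \inf_\Gamma\mathcal F_{h,t}(\Gamma,a)\le\mathcal E_t(\psi,a).$$
By Lemma 7 this proves the upper bounds. Part (a), applied to almost minimizers, gives the lower bounds and shows that the minima are attained.

For almost minimizers there is no loss in either lower semicontinuity estimate. So $\mathcal M(a_h)\to\mathcal M(a)$, which gives strong convergence in $H^1$.

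**(d)** Let $m_h(t)$ be either infimum. The function $m_h(t)+4\pi\tau f_t(\mathfrak h_0)$ is concave and nonincreasing on $[0,\infty)$. Its slopes on $[0,t_1]$ therefore lie between zero and the slope of its chord over $[t_1,t_1+1]$.

That slope is bounded uniformly in $h$, by (b), (c) and the bound on $\partial_t\tau f_t(\mathfrak h_0)$. Hence the $m_h$ are uniformly Lipschitz on $[0,t_1]$, and pointwise convergence for $t>0$ implies uniform convergence. ∎

### Proof of Corollary 2

By Theorem 1(c), it suffices to prove the statements for minimizers $(\psi_\kappa,a_\kappa)$ of $\mathcal E_t$.

The last quotient in (2) is at most $\sqrt{\omega^2+|\psi|^2}-\omega$. Equality holds only at $u=\psi/(\omega+\sqrt{\omega^2+|\psi|^2})$, and there the right side of (1) vanishes. Hence
$$\mathcal E_t^0(\psi,a)\ge\mathbb E\,\mathcal V(|\psi|),\qquad\frac{\mathcal V(y)}{y^2}=\ln t+2\pi t\sum_\omega\Big(\frac1\omega-\frac2{\omega+\sqrt{\omega^2+y^2}}\Big), \tag{29}$$
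with equality for constant $\psi$ and $a=0$. The ratio $\mathcal V(y)/y^2$ increases strictly from $\ln t$ to $\infty$. For $t\ge1$ this forces $\psi_\kappa=0$ and $\operatorname{curl}a_\kappa=B_{\rm ex}$.

For $t<1$ we have $\min\mathcal V<0$. Put $B_\kappa=\operatorname{curl}a_\kappa$. Comparison with the best constant $\psi$ and $a=0$ gives
$$\big[\mathcal E_t^0(\psi_\kappa,a_\kappa)-\min\mathcal V\big]+\kappa^2\|B_\kappa-B_{\rm ex}\|^2\le\kappa^2\|B_{\rm ex}\|^2 .$$
The bracket is nonnegative, so $\|B_\kappa\|^2\le2\langle B_\kappa,B_{\rm ex}\rangle$.

Let $\kappa\to0$ along any sequence. By (29), (9) and Lemma 6, a subsequence satisfies $a_\kappa\rightharpoonup a$ in $H^1$ and $\psi_\kappa\to\psi$ in $\mathcal H$. By Lemma 5 and Fatou's lemma, $\mathcal E_t^0(\psi,a)\le\min\mathcal V$.

So equality holds in (29). Then $u$ is nonzero and independent of $v$, and $\nabla u=-2iau$. It follows that $|u|$ is constant and
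$$-2i|u|^2\operatorname{curl}a=\operatorname{curl}(\bar u\nabla u)=\nabla\bar u\wedge\nabla u=0 .$$
Thus $B_\kappa\rightharpoonup0$, and $\|B_\kappa\|^2\le2\langle B_\kappa,B_{\rm ex}\rangle\to0$. ∎

## 7. The upper critical field

From now on $a=0$ and $b>0$. On $L^2(\mathbb R^3)$ and on $\mathcal H$, the operator $-D^2$ equals $2b(2n+1)+p_3^2$, where $n$ is the Landau level index. On $\mathcal H$ its spectrum is discrete, and $n=p_3=0$ occurs.

**Lemma 15.** *The form $q_\omega$ is a function of $(n,p_3)$. Its minimum is attained at $n=p_3=0$ and equals*
$$\mu_\omega=2\int_0^\infty e^{-2\omega s}\,\mathbb E\big(1-e^{-bs^2(1-v_3^2)/2}\big)ds .$$
*In particular $2\pi t\sum_\omega\mu_\omega=J(b/t^2)$. For $b=1$ and large $\omega$, we have $\omega q_\omega\ge c\min(1,-D^2/\omega^2)$ as forms.*

*Proof.* The form $\omega q_\omega$ belongs to the operator
$$1-\int\frac{2\omega e^{-2\omega|y|}}{4\pi|y|^2}\,T_y\,dy .$$
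The probability density here is completely monotone in $|y|^2$. By Bernstein's theorem it is a mixture of Gaussians $(\sigma/\pi)^{3/2}e^{-\sigma|y|^2}$. By scaling, the law of $\sigma/\omega^2$ does not depend on $\omega$.

The average of $T_y$ over a horizontal circle of radius $\rho$ equals $e^{-b\rho^2/2}L_n(b\rho^2)$ on the $n$-th Landau level, where $L_n$ is the Laguerre polynomial [FHL, §7.4]. By the Laplace transform of $L_n$, the Gaussian average of $T_y$ is
$$e^{-p_3^2/4\sigma}\,\frac\sigma{\sigma+b/2}\Big(\frac{\sigma-b/2}{\sigma+b/2}\Big)^n .$$
For every $\sigma$ this is largest at $n=p_3=0$, which gives $\mu_\omega$.

For $\sigma\ge b/2$ it is at most $e^{D^2/8\sigma}$. Restricting $\sigma/\omega^2$ to a compact subinterval of $(0,\infty)$ of positive probability gives the last claim. ∎

### Proof of Theorem 3

Replace cell averages by integrals over $\mathbb R^3$, and $\operatorname{tr}$ by the ordinary trace. Lemma 11 remains valid, since its proof consists of kernel estimates that are uniform in $x$. Because $\Xi_t(E,E')=4t\sum_\omega\operatorname{Re}[(E-i\omega)^{-1}(E'+i\omega)^{-1}]$, we have
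$$\frac{\pi^2}\lambda\inf\operatorname{spec}(1-\lambda\mathcal L)=\inf_{\|\varphi\|=1}\Big\{\mathcal Q(\varphi)+2\pi t\sum_\omega q_{h,\omega}\Big\}. \tag{30}$$

*Lower bound.* Suppose the expression in braces is bounded above along normalized $\varphi_h$. Then (17)–(19) give $\varphi_h=\psi_h\varphi_*+o(1)$ and (20), with $\|\psi_h\|^2\to w_0$. Keep finitely many frequencies, apply Lemma 15, and then let their number grow. The lower limit of (30) is at least $w_0(\ln t+J(b/t^2))$.

*Upper bound.* Use the trial kernel of Proposition 13 with $\psi(x)=e^{-b(x_1^2+x_2^2)/2-\epsilon x_3^2}$. As $\psi$ is a Schwartz function, the proofs of $\mathcal Q\to\|\psi\|^2\ln t$ and $q_{h,\omega}\le C\omega^{-2}$ are unchanged. So the upper limit of (30) is at most
$$w_0\Big(\ln t+2\pi t\sum_\omega q_\omega(\psi,0)/\|\psi\|^2\Big).$$
Let $\epsilon\to0$, using Lemma 15 and the majorant $q_\omega\le\|D\psi\|^2/4\omega^3$.

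Both bounds hold equally along convergent sequences $(t_h,b_h)$, which gives local uniformity. ∎

### Proof of Theorem 4

By (15), $\mathcal F_{h,t}(\Gamma_n,0)\to0$.

**(a)** Since $u=R_v(\psi-\bar\psi u^2)$,
$$|e_\omega-q_\omega|=2|\operatorname{Re}\langle R_v^*\psi,\bar\psi u^2\rangle|\le\|\psi\|_\infty^2\|\psi\|^2/4\omega^3 .$$
For a normalized $\psi$ with $n=p_3=0$ we get
$$\mathcal E_t(\epsilon\psi,0)=\epsilon^2\big(\ln t+J(b/t^2)\big)+O(\epsilon^4),$$
which is negative for small $\epsilon$. Now apply Theorem 1(b).

**(b)** Suppose that, along a sequence $h\to0$, there are $\Gamma_h\ne\Gamma_n$ with $\mathcal S(\Gamma_h)\le\mathcal I(\alpha_h)$. Then $\varphi_h=\varphi_{\alpha_h}$ is nonzero, and $E_{h,t}(\varphi_h)\le0$ by (14). By Theorem 1(a) and the positivity hypothesis, $\epsilon_h:=\|\varphi_h\|\to0$.

By (13) and homogeneity, Proposition 12 applies to $\varphi_h/\epsilon_h$. Along a subsequence, $\varphi_h/\epsilon_h\to\psi\varphi_*$ with $\psi\ne0$, and $\liminf\epsilon_h^{-2}\mathcal Q(\varphi_h)\ge\|\psi\|^2\ln t$.

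Let $\psi'$ be smooth, and let $\varphi_h'$ and $M'$ come from Proposition 13. Apply (Lip) to the Lipschitz function $F_1=\min(\sqrt F,1)$, and use (17):
$$e_{h,\omega}(\varphi_h)^{1/2}\ge\big\|F_1(|1+\epsilon_hM'|)\big\|_\tau-C\|\varphi_h-\epsilon_h\varphi_h'\| .$$
We have $\|M'\|\le C$, and $F(s)\sim\frac12(s^2-1)^2$ as $s\to1$. So the square of the first term on the right is $\epsilon_h^2(q_\omega(\psi',0)+o(1))$.

Letting $\psi'\to\psi$ gives $\liminf\epsilon_h^{-2}e_{h,\omega}\ge q_\omega(\psi,0)\ge\mu_\omega\|\psi\|^2$. Therefore
$$0\ge\liminf\epsilon_h^{-2}E_{h,t}(\varphi_h)\ge\big(\ln t+J(b/t^2)\big)\|\psi\|^2>0,$$
a contradiction.

**(c)** We claim that there is $\Omega_0$, depending only on $\Lambda_1$, such that
$$e_\omega(\psi,0)\ge\mu_\omega\|\psi\|^2\quad\text{for all }\psi\in\mathcal H\text{ and }\omega\ge\Omega_0\sqrt b. \tag{31}$$
This implies (c). Indeed, put $y_0=\pi^2/\Omega_0^2$. If $b/t^2\le y_0$, then (31) gives $\mathcal E_t\ge(\ln t+J(b/t^2))\|\psi\|^2$. Otherwise (9) gives $\mathcal E_t\ge(\ln t+cJ(y_0))\|\psi\|^2$. So $t_*=e^{-cJ(y_0)}$ works.

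To prove (31), scale to $b=1$. Then $\omega\mu_\omega\le C\omega^{-2}$. By (8), we may assume $\|\psi-2\omega u\|\le\frac12\|\psi\|$, since otherwise (31) holds for large $\omega$. Hence $\|\psi\|\le4\omega\|u\|_4$.

Split $\psi=\psi_0+\psi_1$ with $\psi_0=1(-D^2\le E_0)\psi$. By Lemma 15 we can fix $E_0$ so large that, for large $\omega$,
$$\langle S\psi_0,S\psi_1\rangle=0,\qquad\|S\psi_0\|^2\ge\omega\mu_\omega\|\psi_0\|^2,\qquad\|S\psi_1\|^2\ge16\,\omega\mu_\omega\|\psi_1\|^2. \tag{32}$$
The function $\psi_0$ lies in a fixed finite-dimensional space of smooth functions. So $\|S\psi_0\|_4\le C\|\psi\|/\omega\le C\|u\|_4$. With $y=2\omega\|u\|_4^2$ and $\epsilon=C/\omega$, this reads $\|S\psi_0\|_4\|u\|_4\le\epsilon y$.

Let $N$ be as in (7) and put $Z=S\psi_1+N$. Then $\psi=2\omega u+S\psi_0+Z$. For $\epsilon\le1$, Hölder's inequality gives
$$\|\psi u\|\le2y+\|Z\|,\qquad|\langle S\psi_0,N\rangle|\le\|S\psi_0\|_4\|u\|_4\|\psi u\|\le\epsilon y(2y+\|Z\|).$$
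By (8) and the orthogonality in (32), for small $\epsilon$,
$$\omega e_\omega\ge\|S\psi_0\|^2+\|Z\|^2+y^2+2\operatorname{Re}\langle S\psi_0,N\rangle\ge\|S\psi_0\|^2+\tfrac12(\|Z\|^2+y^2).$$
Finally, $\|S\psi_1\|\le\|Z\|+\|\psi u\|\le2(\|Z\|+y)$. Hence
$$\omega e_\omega\ge\|S\psi_0\|^2+\tfrac1{16}\|S\psi_1\|^2,$$
and (32) gives (31). ∎

## References

[BP] J.-B. Bru, W. de Siqueira Pedra, *Microscopic foundations of the Meißner effect: thermodynamic aspects*, arXiv:1610.02993.

[CS] I. Chenn, I. M. Sigal, *Vortex lattices and the Bogoliubov–de Gennes equations*, arXiv:2012.03116.

[DHM1] A. Deuchert, C. Hainzl, M. O. Maier, *Microscopic derivation of Ginzburg–Landau theory and the BCS critical temperature shift in a weak homogeneous magnetic field*, Probab. Math. Phys. 4 (2023); arXiv:2105.05623.

[DHM2] A. Deuchert, C. Hainzl, M. O. Maier, *Microscopic derivation of Ginzburg–Landau theory and the BCS critical temperature shift in general external fields*, Calc. Var. PDE 62 (2023), 203.

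[E] G. Eilenberger, *Transformation of Gorkov's equation for type II superconductors into transport-like equations*, Z. Phys. 214 (1968), 195.

[EFS] L. Erdős, S. Fournais, J. P. Solovej, *Second order semiclassics with self-generated magnetic fields*, Ann. Henri Poincaré 13 (2012), 671.

[FH] K. Fan, A. J. Hoffman, *Some metric inequalities in the space of matrices*, Proc. Amer. Math. Soc. 6 (1955), 111.

[FHL] R. L. Frank, C. Hainzl, E. Langmann, *The BCS critical temperature in a weak homogeneous magnetic field*, J. Spectr. Theory 9 (2019), 1005; arXiv:1706.05686.

[FHNS] R. L. Frank, C. Hainzl, S. Naboko, R. Seiringer, *The critical temperature for the BCS equation at weak coupling*, J. Geom. Anal. 17 (2007), 559.

[FHO] R. L. Frank, C. Hainzl, D. H. Ou Yang, *From Bogoliubov–de Gennes to Ginzburg–Landau: critical points near $T_c$ in the non-magnetic case*, arXiv:2605.26008.

[FHSS1] R. L. Frank, C. Hainzl, R. Seiringer, J. P. Solovej, *Microscopic derivation of Ginzburg–Landau theory*, J. Amer. Math. Soc. 25 (2012), 667.

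[FHSS2] R. L. Frank, C. Hainzl, R. Seiringer, J. P. Solovej, *The external field dependence of the BCS critical temperature*, Comm. Math. Phys. 342 (2016), 189.

[HHSS] C. Hainzl, E. Hamza, R. Seiringer, J. P. Solovej, *The BCS functional for general pair interactions*, Comm. Math. Phys. 281 (2008), 349.

[HW] E. Helfand, N. R. Werthamer, *Temperature and purity dependence of the superconducting critical field, $H_{c2}$. II*, Phys. Rev. 147 (1966), 288.

[JM] R. Johnson, J. Moser, *The rotation number for almost periodic potentials*, Comm. Math. Phys. 84 (1982), 403.

[K] S. Kotani, *Ljapunov indices determine absolutely continuous spectra of stationary random one-dimensional Schrödinger operators*, in Stochastic Analysis, North-Holland, 1984.

[KKSL] I. Kosztin, Š. Kos, M. Stone, A. J. Leggett, *Free energy of an inhomogeneous superconductor: a wave function approach*, arXiv:cond-mat/9803317.

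[LO] A. I. Larkin, Yu. N. Ovchinnikov, *Quasiclassical method in the theory of superconductivity*, Sov. Phys. JETP 28 (1969), 1200.

[LR] M. Lemm, B. Roos, *A first-order phase transition in spin-imbalanced BCS theory of superconductivity*, arXiv:2610.38961.

[LT] E. H. Lieb, W. E. Thirring, *Bound for the kinetic energy of fermions which proves the stability of matter*, Phys. Rev. Lett. 35 (1975), 687.

[R] B. Roos, *Linear criterion for an upper bound on the Bardeen–Cooper–Schrieffer critical temperature*, arXiv:2407.00796.

[S] N. Schopohl, *Transformation of the Eilenberger equations of superconductivity to a scalar Riccati equation*, arXiv:cond-mat/9804064.
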